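\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Aq}{\mathcal A^q}
\newcommand{\Dq}{\mathcal D^q}
\newcommand{\LL}{\mathcal L}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\vr}{\varrho}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

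\begin{document}
\title[Subellipticity on subanalytic pseudoconvex domains]{Complex germs and subellipticity\\ on subanalytic pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a bounded pseudoconvex subanalytic open set in $\C^n$ whose boundary contains no complex analytic germ of dimension $q$. We prove, with no regularity assumption on the boundary, that the $\db$-Neumann problem on $(0,q)$-forms is subelliptic. In particular, the theorem of Kohn, Diederich and Forn\ae ss holds for real analytic boundaries with arbitrary singularities. When the boundary is locally a continuous graph, the condition is also necessary, and the points where subellipticity fails form a subanalytic set.
\end{abstract}

\maketitle

\section{Introduction and Main Results}
\label{sec:intro}

For $X\subset\C^n$, let $\Aq(X)$ be the set of points at which $X$ contains a complex analytic germ of dimension $q$. Much of the interest in this set comes from the $\db$-Neumann problem. Kohn \cite{kohn}, using the work of Diederich and Forn\ae ss \cite{df}, proved a subelliptic estimate for $(0,q)$-forms on every bounded pseudoconvex domain $\Omega$ with nonsingular real analytic boundary. The geometric reason is that $\Aq(X)$ is empty for $q\ge1$ when $X$ is a compact real analytic set \cite{df}. This geometric fact holds for singular $X$ as well, and so does the theorem of Adamus, Randriambololona and Shafikov \cite{ars} that $\Aq(X)$ is closed and semianalytic for every real analytic $X$. Kohn's argument, on the other hand, needs a smooth boundary. We show that the estimate itself does not.

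Let $\Omega\subset\C^n$ be a bounded pseudoconvex open set, and let $1\le q\le n$. Denote by $\Dq$ the space of square integrable $(0,q)$-forms in $\Dom\db\cap\Dom\db^*$, and put $Q(u)=\|\db u\|^2+\|\db^*u\|^2$. We write $\|u\|_\ve$ for the norm in the Sobolev space $W^\ve(\C^n)$ of the extension of $u$ by zero. (On a Lipschitz domain, and for $\ve<1/2$, it is equivalent to the norm of $W^\ve(\Omega)$.) A \emph{subelliptic estimate} is an inequality
\begin{equation}\label{e:sub}
\|u\|_\ve^2\le C\,Q(u)
\end{equation}
with some $\ve,C>0$. It holds \emph{at a point} $p\in\partial\Omega$ if it holds for all $u\in\Dq$ supported in some neighbourhood of $p$.

\begin{theorem}
\label{t:1}
Let $\Omega$ be a bounded pseudoconvex subanalytic open subset of $\C^n$. If $\partial\Omega$ contains no complex analytic germ of dimension $q$, then a subelliptic estimate holds for all $u\in\Dq$. In general, a subelliptic estimate for $(0,q)$-forms holds at every boundary point outside the closure of $\Aq(\partial\Omega)$.
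\end{theorem}

In the first case the $\db$-Neumann operator $N_q$ therefore maps $L^2$ into $W^\ve$, and is compact. Since the components of the complement of a closed real analytic subset of $\C^n$ are semianalytic, the result of \cite{df} quoted above gives the following.

\begin{corollary}
\label{c:1}
Let $X$ be a compact real analytic subset of $\C^n$, with arbitrary singularities. On every bounded pseudoconvex component of $\C^n\setminus X$, a subelliptic estimate holds in every degree $q\ge1$.
\end{corollary}

For $C^\infty$ pseudoconvex boundaries, Catlin \cite{cat1,cat2} proved that subellipticity is equivalent to finite type. For nonsmooth boundaries, subelliptic estimates were obtained by Henkin, Iordan and Kohn \cite{hik} and by Michel and Shaw \cite{ms} on piecewise smooth strictly pseudoconvex domains, by Straube \cite{str1} on transverse intersections of smooth pseudoconvex domains of finite type, and by Zimmer \cite{zim} on convex domains with Gromov hyperbolic Kobayashi metric. All these domains are Lipschitz. There are also criteria on general Lipschitz domains which assume that suitable plurisubharmonic weights exist; see \cite{str1,har}.

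The domains in Theorem~\ref{t:1} may have cusps, and their boundaries need not be topological manifolds. They need not even have a bounded plurisubharmonic exhaustion. For instance, Corollary~\ref{c:1} applies to
\[
\{(z_1,z_2)\in\C^2: |z_1|^2+|z_2|^4<|z_2|^2\},
\]
which the map $(z_1/z_2,z_2)$ identifies with a ball minus a complex line.

The converse of Theorem~\ref{t:1} requires some hypothesis, because removing a complex hyperplane from a ball does not change its $L^2$ Dolbeault complex. A very weak one is enough.

\begin{theorem}
\label{t:2}
Let $\Omega$ be a bounded pseudoconvex subanalytic open subset of $\C^n$ which, near each boundary point, is the region above the graph of a continuous function in suitable real affine coordinates. Then the set of boundary points at which no subelliptic estimate for $(0,q)$-forms holds is exactly the closure of $\Aq(\partial\Omega)$. This set is subanalytic.
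\end{theorem}

\begin{remark}
On bounded convex domains, a $q$-dimensional germ in the boundary also obstructs compactness of $N_q$ \cite{fs}. On smooth pseudoconvex domains it need not \cite{wyz}. We do not know whether it does in the setting of Theorem~\ref{t:2}.
\end{remark}

The singularities of $\partial\Omega$ will be controlled by a structure theorem, for which we need a definition. We write $\B(p,r)$ for the open Euclidean ball with centre $p$ and radius $r$.

\begin{definition}
\label{d:cone}
A number $r\in(0,1]$ is \emph{admissible} at $p\in\partial\Omega$ if for every connected component $U$ of $\Omega\cap\B(p,r)$ there is a unit vector $\nu$ such that
\[
\B(z+s\nu,rs)\subset\Omega\qquad\text{for all } z\in U,\ 0<s\le r.
\]
We call $p$ a \emph{cone point} if some number is admissible at $p$.
\end{definition}

\begin{theorem}
\label{t:3}
Let $\Omega$ be a bounded pseudoconvex subanalytic open subset of $\C^n$. The set $Z$ of boundary points which are not cone points is compact and subanalytic. It is covered by the images of finitely many holomorphic maps of rank less than $n$. In particular, $Z$ is pluripolar.
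\end{theorem}

The proof of Theorem~\ref{t:1} has four steps. In Section~\ref{sec:contact}, a uniform version of the Segre variety argument of \cite{df,ars} turns the absence of complex germs into a {\L}ojasiewicz inequality for complex discs. In Section~\ref{sec:weights} we obtain from this inequality a plurisubharmonic function with large Hessian and logarithmic growth; that step applies to any bounded pseudoconvex set. The $L^2$ theory requires bounded weights, so this function must be truncated. In Section~\ref{sec:cone} we prove Theorem~\ref{t:3} and make the pluripolarity of $Z$ quantitative. In Section~\ref{sec:proofs} we carry out the truncation, by translations near cone points and by a polynomial that is very small on $Z$ elsewhere.

Throughout, $c$ and $C$ denote positive constants which may change from line to line and do not depend on the small parameter under discussion.

\section{Order of contact with a subanalytic set}
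\label{sec:contact}

We call a set or a map \emph{definable} if it is globally subanalytic. Bounded subanalytic sets are definable, and so is any set described in terms of definable sets by a first order formula.

\begin{remark}
\label{rem:sub}
We shall use the following standard facts (see \cite{bm,dm}).

(1) The connected components of the members of a definable family are bounded in number and form a definable family. A definable set with empty interior is nowhere dense. If $X$ is definable of dimension $m$, then the points of $X$ near which it is not an $m$-dimensional analytic manifold form a definable set of smaller dimension.

(2) A positive definable function of $r\in(0,1)$ lies between $r^N$ and $r^{-N}$ for some $N$ and all small $r$.

(3) (Uniformization.) A compact subanalytic set is the image of a compact real analytic manifold of the same dimension under a real analytic map.

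(4) (Wing lemma.) Suppose that $E\subset\C^n$ is definable and that $\overline E$ contains a nonempty open subset $\omega$ of $\R^n$. Then $E$ contains a \emph{wing} at some $x_0\in\omega$. By this we mean an $\R^n$-valued real analytic germ $g(x,t)$ at $(x_0,0)\in\R^n\times\R$ such that
\[
g(x,0)=0,\qquad x+ig(x,t)\in E\quad\text{for } t>0.
\]
Indeed, choose definably $w(x,t)\in E$ with $|w(x,t)-x|<t$. By the Puiseux theorem with parameters \cite{paw}, $w(x,t^k)$ extends analytically to a neighbourhood of some $(x_0,0)$, for some $k$. Now take its real part as the new variable $x$.
\end{remark}

The first lemma says that, in a Noetherian family, contact of a fixed finite order forces the existence of a complex germ. The ideal $I$ in its proof is a formal counterpart of the intersections of Segre varieties in \cite{df} and \cite[\S\,2]{ars}.

\begin{lemma}
\label{l:noeth}
Let $A$ be a Noetherian $\C$-algebra, and let $\vr\in A[[z,w]]$, where $z$ and $w$ are $n$-tuples of variables. Let $\Sigma$ be a set of $\C$-algebra homomorphisms $s:A\to\C$ such that each image $\vr_s$ of $\vr$ converges and $\vr_s(z,\bar z)$ is real-valued. There is an integer $\kappa$ with the following property. If $s\in\Sigma$ and
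\[
\vr_s\bigl(\gamma(t),\overline{\gamma(t)}\bigr)=O(|t|^{\kappa+1})
\]
for a holomorphic immersion $\gamma:(\C^q,0)\to(\C^n,0)$, then $\{\vr_s(z,\bar z)=0\}$ contains a complex analytic germ of dimension $q$ at $0$.
\end{lemma}

\begin{proof}
Suppose that for each $k$ there is a counterexample $(s_k,\gamma_k)$ with $\kappa=k$. Let $\K$ be the ultrapower of $\C$ with respect to a nonprincipal ultrafilter on $\N$. It is a field with a conjugation; a bar over a series will mean conjugation of its coefficients. Taken coefficientwise, our sequences define $\vr^*\in\K[[z,w]]$ and $\gamma^*\in\K[[t]]^n$. The linear part of $\gamma^*$ is injective, and
\begin{equation}\label{e:pol}
\vr^*(\gamma^*(t),\bar\gamma^*(t'))=0 .
\end{equation}
Let $E\subset\K[[z]]$ be the $\K$-linear span of the coefficients of $\vr^*$, viewed as a series in $w$. By the reality assumption, the span of its coefficients as a series in $z$ is $\bar E\subset\K[[w]]$. Let $I\subset\K[[z]]$ be the ideal generated by all $e\in E$ with $e\circ\gamma^*=0$, and choose generators $e_1,\dots,e_l$ among these. Composition with $\gamma^*$ maps $\K[[z]]/I$ onto $\K[[t]]$. Hence, with $\mm=(z_1,\dots,z_n)$,
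\begin{equation}\label{e:hs}
\dim_\K\K[[z]]/(I+\mm^{N+1})\ge\binom{N+q}{q}\qquad\text{for all }N.
\end{equation}
We claim that
\begin{equation}\label{e:mem}
\vr^*\in\bigl(e_1(z),\dots,e_l(z),\bar e_1(w),\dots,\bar e_l(w)\bigr).
\end{equation}
Fix $N$ and a basis $(b_i)$ of $\K[[z]]/(I+\mm^N)$. Modulo $I+\mm^N$ we have $\vr^*\equiv\sum b_i(z)c_i(w)$ with $c_i\in\bar E$. Each coefficient of $\vr^*(z,\bar\gamma^*(t'))$, as a series in $t'$, belongs to $E$, and so to $I$ by \eqref{e:pol}. Therefore $c_i\circ\bar\gamma^*=0$, which gives $c_i\in\bar I$. Since $N$ is arbitrary, \eqref{e:mem} follows from Krull's intersection theorem.

It remains to transfer \eqref{e:hs} and \eqref{e:mem} to a single index $k$. Each $e_i$ is a finite linear combination of coefficients of $\vr^*$. Represent the scalars in these combinations by sequences. Let $B\subset\C^\N$ be the ring generated by these sequences, their conjugates, and all $(s_k(a))_k$ with $a\in A$. Then $B$ is Noetherian, and its image $B'$ in $\K$ contains the coefficients of $\vr^*$, $e_i$ and $\bar e_i$.

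The relation \eqref{e:mem} holds in $B'[1/b][[z,w]]$ for some nonzero $b\in B'$. Indeed, it holds over the fraction field of $B'$, by linear algebra on jets and Krull's theorem. Over this field, choose a finite standard basis of the ideal in \eqref{e:mem}, taking initial terms of lowest degree. We may take its members to be combinations of the $e_i,\bar e_i$ with coefficients in $B'[z,w]$. Let $b$ be the product of their initial coefficients. Formal division of $\vr^*$ by this basis has remainder zero and inverts only factors of $b$.

The kernel of $B\to B'$ is finitely generated. Hence, for some $k$, evaluation at $k$ vanishes on this kernel and not on a representative of $b$. It thus defines a homomorphism $B'[1/b]\to\C$. The images $e_{i,k}$ of the $e_i$ converge, and $\vr_{s_k}$ lies in the ideal generated by the $e_{i,k}(z)$ and $\bar e_{i,k}(w)$, formally and therefore also in $\C\{z,w\}$. So the germ $V=\{e_{1,k}=\dots=e_{l,k}=0\}$ is contained in $\{\vr_{s_k}(z,\bar z)=0\}$. The rank of a matrix does not increase under a ring homomorphism, so \eqref{e:hs} holds for the ideal $(e_{i,k})$, for all $N$. Thus $\dim V\ge q$, contrary to the choice of $s_k$.
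\end{proof}

\begin{proposition}
\label{p:strat}
Let $X\subset\C^n$ be a nonempty compact subanalytic set. There are an integer $\kappa\ge1$ and a compact subanalytic $Y\subset X$, with $\dim Y<\dim X$, such that $X\setminus Y$ is an analytic manifold and the following holds. If $x\in X\setminus Y$ and $\dist(\gamma(t),X)^2=O(|t|^{\kappa+1})$ for a holomorphic immersion $\gamma:(\C^q,0)\to(\C^n,x)$, then $x\in\Aq(X)$.
\end{proposition}

\begin{proof}
Let $m=\dim X$, and let $\pi:\mathcal M\to X$ be a uniformization. Let $Y$ consist of the points near which $X$ is not an $m$-dimensional analytic manifold, together with the images of the points where $\pi$ has rank less than $m$. Cover the $m$-dimensional components of $\mathcal M$ by finitely many closed coordinate cubes. It suffices to treat the points $x=\pi(s)\notin Y$ with $s$ in one such cube $K$.

The ring $\mathcal O(K)$ of complex-valued real analytic germs along $K$ is Noetherian, by Frisch's theorem \cite{fri}. Regard $\pi$ as a map to $\R^{2n}$, and put $J=\det(\pi'^{\,T}\pi')$. Then $J(s)\ne0$, and $\pi$ parametrizes $X$ near $x$. For small $z$, the point of $X$ nearest to $x+z$ is $\pi(s+y)$, where $y$ is the small solution of
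\[
\pi'(s+y)^T\bigl(\pi(s+y)-\pi(s)-z\bigr)=0.
\]
The Jacobian determinant of this system with respect to $y$, at $y=0$, $z=0$, is $J(s)$. By the formal implicit function theorem, the Taylor coefficients of $\dist(x+z,X)^2$ in $(z,\bar z)$ are therefore the values at $s$ of fixed elements of $\mathcal O(K)[1/J]$. Apply Lemma~\ref{l:noeth} to this ring.
\end{proof}

\begin{corollary}
\label{c:tame}
If $X$ is compact and subanalytic, then $\overline{\Aq(X)}$ is subanalytic.
\end{corollary}

\begin{proof}
Let $X'$ be the set of $x\in X\setminus Y$ which admit an immersion as in Proposition~\ref{p:strat}. It is definable, since only the $\kappa$-jet of $\gamma$ matters, and $X'\subset\Aq(X)$. An irreducible $q$-dimensional germ in $X$ either lies in $Y$, or has regular points outside $Y$ arbitrarily close to its base point. Hence $\overline{\Aq(X)}=\overline{X'}\cup\overline{\Aq(Y)}$, and we conclude by induction on $\dim X$.
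\end{proof}

By a \emph{$q$-disc of radius $r$} centred at $z$ we mean the image of a holomorphic map
\[
f(t)=z+U(t,h(t)),\qquad t\in\C^q,\ |t|<r,
\]
where $U$ is unitary, $h(0)=0$ and $\|h'\|\le1$. Each point $f(t)$ with $|t|<r/2$ is the centre of a $q$-disc of radius $r/2$ contained in the given one.

\begin{proposition}
\label{p:loj}
Let $X$ be a compact subanalytic set with $\Aq(X)=\varnothing$. There is $T\ge1$ such that, for all small $r$, every $q$-disc of radius $r$ has a point at distance at least $r^T$ from $X$.
\end{proposition}

\begin{proof}
We use induction on $\dim X$, starting with the empty set. Take $Y$ and $\kappa$ from Proposition~\ref{p:strat}, and let $T'$ be an exponent for $Y$. The definable function $\vr=\dist(\cdot,X)^2$ is analytic near $X\setminus Y$. Put
\[
X_r=\{x\in X:\dist(x,Y)\ge r^{T'+1}\}.
\]
Suppose that a $q$-disc of small radius $r$ lies within $r^T$ of $X$, where $T\ge T'+1$. The concentric disc of radius $r/2$ has a point at distance at least $(r/2)^{T'}$ from $Y$. Recentre there, and translate to a nearest point of $X$. We obtain a $q$-disc $f$ of radius $r/2$ with $f(0)\in X_r$ and $\vr\circ f\le4r^{2T}$.

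Consider the polynomial maps $\gamma$ of degree at most $\kappa$ with $\gamma(0)\in X_r$, with $|\gamma'(0)v|\ge|v|$ for all $v$, and with coefficients bounded by $r^{-\kappa-1}$. They form a compact set, which contains the $\kappa$-jet of $f$ by Cauchy's estimates. On this set the $\kappa$-jet of $\vr\circ\gamma$ at $0$ never vanishes, by Proposition~\ref{p:strat}. By Remark~\ref{rem:sub}\,(2), its norm is at least $r^N$ for some $N$. By the same remark, there is $N'$ such that $\vr$ is of class $C^{\kappa+1}$, with norm at most $r^{-N'}$, within distance $r^{N'}$ of $X_r$. After increasing $N$, the derivatives of $\vr\circ f$ of order $\kappa+1$ are thus bounded by $r^{-N}$ for $|t|\le r^N$. Note that $N$ does not depend on $T$. Taylor's formula on the ball of radius $s=r^{2N+1}$ gives
\[
c\,r^Ns^\kappa\le4r^{2T}+Cr^{-N}s^{\kappa+1}=4r^{2T}+Cr^{N+1}s^\kappa .
\]
If $2T>N+(2N+1)\kappa$, this is false for small $r$.
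\end{proof}

\section{Plurisubharmonic weights}
\label{sec:weights}

From now on we assume, after a translation and a dilation, that $\Omega\subset\B(0,1/10)$. We put
\[
d=\dist(\cdot,\partial\Omega),\qquad\vp=-\log d\qquad\text{on }\Omega .
\]
The function $\vp$ is plurisubharmonic, and $\vp>1$. In this section $\Omega$ is pseudoconvex but need not be subanalytic.

Let $\LL\lambda(z;v)=\sum\lambda_{z_j\bar z_k}(z)v_j\bar v_k$ be the complex Hessian of a function $\lambda$. Write $\Delta\lambda$ for its trace, and $\Delta_W\lambda$ for its trace on a complex subspace $W$. For continuous $\lambda$, the notation $H_q\lambda\ge h$ means that $\Delta_W\lambda\ge h$, as distributions, for every $q$-dimensional $W$. The condition $H_q\lambda\ge0$ says that $\lambda$ is subharmonic on affine complex $q$-planes. It is local, and it is preserved by sums and maxima.

\begin{proposition}
\label{p:psi}
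Suppose that the conclusion of Proposition~\ref{p:loj} holds for $X=\partial\Omega$, and let $\eta=1/(24nT)$. There are a constant $C_0$ and a continuous plurisubharmonic function $\psi$ on $\Omega$ such that
\[
\vp\le\psi\le C_0\,\vp\qquad\text{and}\qquad H_q\psi\ge c\,d^{-\eta}.
\]
\end{proposition}

We need holomorphic functions that detect the boundary. Skoda's division theorem \cite{sko}, applied to the generators $z_i-a_i$ with exponent $\alpha=2$ and weight $e^{-4n\vp}$, gives for each $a\in\partial\Omega$ holomorphic functions $h_1,\dots,h_n$ on $\Omega$ such that
\begin{equation}\label{e:skoda}
\sum_i(z_i-a_i)h_i=1,\qquad
\int_\Omega\frac{\sum|h_i|^2\,d^{4n}}{|z-a|^{4n-4}}\le2\int_\Omega\frac{d^{4n}}{|z-a|^{4n-2}}\le1 .
\end{equation}
In particular $\int\sum|h_i|^2d^{4n}\le1$. Let $F:\Omega\to\ell^2$ be the holomorphic map whose components are an orthonormal basis of the Bergman space with weight $d^{4n}$. Then
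\begin{equation}\label{e:F}
d^{-1}\le|F|\le Cd^{-3n}.
\end{equation}
The lower bound follows from \eqref{e:skoda} with $a$ a nearest boundary point, and the upper bound from the mean value inequality.

For a holomorphic map $G$ from $\Omega$ to a Hilbert space, put $\Jac G=G_{z_1}\wedge\dots\wedge G_{z_n}$. In an orthonormal basis, this is the list of all $n\times n$ Jacobian determinants of components of $G$. The Jacobian determinant of $n$ functions $\langle G,e_i\rangle$ equals $\langle\Jac G,e_1\wedge\dots\wedge e_n\rangle$.

The next lemma constructs a weight whose Hessian can be small only along large discs. Repeated adjunction of Jacobian determinants is familiar from Kohn's algorithm \cite{kohn}. The passage from bounds on derivatives to discs in $\Omega$ is a finite order version of the Cartan--Thullen argument.

\begin{lemma}
\label{l:chart}
Fix $0<\eta<1$. For every small $\delta>0$ there is a smooth plurisubharmonic function $\lambda$ on $\Omega$, with $0\le\lambda\le(\log\frac1\delta)^C\vp$, which has the following property. If $\delta/2\le d(p)\le5\delta$ and $\Delta\lambda(p)\le\delta^{-3}$, then there is a holomorphic map $f$ from the unit ball of $\C^n$ to $\Omega$ such that $f(0)=p$,
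\begin{equation}\label{e:chart}
d\circ f\le C\delta^{1/(3n)},\qquad\text{and}\qquad
\LL\lambda(p;f'(0)\xi)\ge c\,\delta^{6\eta}|\xi|^2\quad\text{for all }\xi\in\C^n .
\end{equation}
\end{lemma}

\begin{proof}
Let $k=\lceil13n^2/\eta\rceil$ and $L=1+k\lceil4n/\eta\rceil$. To each sequence $t_0,\dots,t_L$ of powers of $2$ in $[1,\delta^{-4n}]$ associate the maps
\[
G_0=(z,\,F/t_0),\qquad G_j=\bigl(G_{j-1},\ t_j^{-1}\Jac G_{j-1}\bigr),\quad1\le j\le L .
\]
Let $\lambda$ be the sum of the functions $\log(1+|G_j|^2)$ over all $j$ and all such sequences. There are $O((\log\frac1\delta)^{L+1})$ terms. By \eqref{e:F} and Cauchy's estimates, $|G_j|\le Cd^{-C}$ for all of them. This gives the bound on $\lambda$. Now fix $p$ as in the statement.

\smallskip
\emph{Step 1. Choice of the sequence.} Let $t_0$ be the largest power of $2$ not exceeding $|F(p)|$, and inductively let $t_j$ be the largest one not exceeding $|\Jac G_{j-1}(p)|$. By \eqref{e:F}, $1/(10\delta)\le t_0\le\delta^{-4n}$. By construction $|G_j(p)|\le C$. If $t_0,\dots,t_j$ lie in the allowed range, then $G_j$ occurs in $\lambda$. Since the Hessian of $\log(1+|G|^2)$ is at least $|G'v|^2/(1+|G|^2)^2$, we get
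\begin{equation}\label{e:dG}
|G_j'(p)v|^2\le C\,\LL\lambda(p;v)\le C\delta^{-3}|v|^2 .
\end{equation}
Hence $t_{j+1}\le\delta^{-4n}$ as well. Moreover $1\le t_1\le\dots\le t_L$, because $G_0$ contains $z$ and $G_j$ contains $G_{j-1}$. So the whole sequence is allowed. By the choice of $L$, we can fix $j$ with $1\le j\le L-k$ and
\begin{equation}\label{e:pig}
t_{j+k}\le\delta^{-\eta}\,t_j .
\end{equation}

\smallskip
\emph{Step 2. Coordinates.} Let $V_l$ be the set of functions $\langle G_l,e\rangle$ with $|e|\le1$. These sets increase with $l$, and their members are bounded by $C$ at $p$. Choose an orthonormal basis $e_1,\dots,e_n$ of the image of $G_{j-1}'(p)$, and put
\[
g_i=\langle G_{j-1},e_i\rangle,\qquad J=t_j^{-1}\det(\partial g/\partial z).
\]
Then $J\in V_j$ and $1\le|J(p)|<2$, so $g$ is a coordinate system at $p$. Let $D_i=J\,\partial/\partial g_i$. By Cramer's rule, $t_jD_ih$ is the Jacobian determinant of $g$ with $g_i$ replaced by $h$. Therefore
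\[
D_iV_l\subset(t_{l+1}/t_j)\,V_{l+1}\subset\delta^{-\eta}\,V_{l+1}\qquad\text{for } j\le l<j+k,
\]
by \eqref{e:pig}. It follows that $|D_{i_1}\cdots D_{i_m}h(p)|\le C\delta^{-\eta m}$ for $m\le k$ and all $h\in V_j$, including $h=J$. Now $\partial/\partial g_i=J^{-1}D_i$. So a derivative of $h$ of order $m$ in the coordinates $g$ is a fixed linear combination of products of powers of $J^{-1}$ and of $D$-derivatives of $J$ and $h$, with $m$ operators $D_i$ in each product. Such a derivative is thus $O(\delta^{-\eta m})$ at $p$. In other words, in the coordinates
\[
w=\delta^{-\eta}(g-g(p)),
\]
the Taylor coefficients of order at most $k$ of every $h\in V_0$ are bounded by $C$.

\smallskip
\emph{Step 3. A polynomial map into $\Omega$.} Let $P(w)$ be the Taylor polynomial of degree $k$ of $z$ in these coordinates. Given $a\in\partial\Omega$, take $h_i$ as in \eqref{e:skoda}. Then $h_i/t_0\in V_0$; let $H_i(w)$ be its Taylor polynomial of degree $k$. The polynomial $\sum(P_i-a_i)H_i-1/t_0$ has bounded coefficients and no terms of degree $\le k$. For $|w|\le\delta^\eta$ its modulus is at most $C\delta^{k\eta}\le1/(2t_0)$. Hence $|P(w)-a|\ge c/t_0\ge c\,\delta^{4n}$. This holds for every $a\in\partial\Omega$, and $P(0)=p\in\Omega$. By connectedness,
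\[
P(w)\in\Omega\quad\text{and}\quad d(P(w))\ge c\,\delta^{4n}\qquad\text{for }|w|\le\delta^\eta .
\]

\smallskip
\emph{Step 4. The image stays near the boundary.} Choose $h=\langle F,e\rangle/t_0\in V_0$ with $|e|=1$ and $h(p)\ge1$. By Step 3 and \eqref{e:F}, $|h\circ P|\le C\delta^{-12n^2}$ for $|w|\le\delta^\eta$. The $k$-jet of $h\circ P$ is that of $h$ in the coordinates $w$, so it is bounded. By Cauchy's estimates, for $|w|\le\delta^{2\eta}$,
\[
|h(P(w))-h(p)|\le C\delta^{2\eta}+C\delta^{k\eta-12n^2}\le\tfrac12 .
\]
Thus $|F(P(w))|\ge t_0/2\ge c/\delta$, and \eqref{e:F} gives $d(P(w))\le C\delta^{1/(3n)}$.

Put $f(\xi)=P(\delta^{2\eta}\xi)$. If $v=f'(0)\xi$, then $|G_{j-1}'(p)v|=|g'(p)v|=\delta^{3\eta}|\xi|$. The second inequality in \eqref{e:chart} now follows from \eqref{e:dG}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:psi}]
Let $\lambda$, $p$ and $f$ be as in Lemma~\ref{l:chart}, and let $W$ be a $q$-dimensional subspace. Restrict $f$ to $f'(0)^{-1}W$, and let $\sigma$ be the smallest singular value of the derivative of this restriction at $0$. By \eqref{e:chart}, $\sigma^2\Delta_W\lambda(p)\ge c\,\delta^{6\eta}$. Since $f$ is bounded, $\|f'(\xi)-f'(0)\|\le\sigma/2$ for $|\xi|\le c\sigma$. So the image of $f$ contains a $q$-disc of radius $c\sigma^2$, which is a graph over $p+W$. By hypothesis and \eqref{e:chart}, $\sigma^2\le C\delta^{1/(3nT)}=C\delta^{8\eta}$. Therefore
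\begin{equation}\label{e:good}
\Delta_W\lambda(p)\ge c\,\delta^{-2\eta}.
\end{equation}

Let $\tilde\lambda(z)$ be the mean of $\lambda$ over $\B(z,\delta/4)$. On $\{d>\delta/3\}$, both $\lambda$ and $\tilde\lambda$ are bounded by $K_\delta=(\log\frac1\delta)^C$. Suppose that $\delta<d(z)<4\delta$. Integration by parts against a cutoff function shows that the mean of $\Delta\lambda$ over $\B(z,\delta/4)$ is at most $CK_\delta\delta^{-2}$. Hence $\Delta\lambda\le\delta^{-3}$ on at least half of this ball, by volume. There \eqref{e:good} holds, and elsewhere $\Delta_W\lambda\ge0$. So $H_q\tilde\lambda\ge c\,\delta^{-2\eta}$ on $\{\delta<d<4\delta\}$.

Define
\[
\psi_\delta=\begin{cases}\max\{\tilde\lambda,\ 2K_\delta\log(\delta/d)\}&\text{where }d>\delta/3,\\ 2K_\delta\log(\delta/d)&\text{where }d<\delta/2.\end{cases}
\]
The two formulas agree on the overlap. The function $\psi_\delta$ is continuous and plurisubharmonic, equals $\tilde\lambda$ on $\{d>\delta\}$, and satisfies $0\le\psi_\delta\le2K_\delta\vp$. It remains to put $\psi=\vp+|z|^2+\sum\delta^\eta\psi_\delta$, where $\delta$ runs over all sufficiently small powers of $2$.
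\end{proof}

\section{Cone points of the boundary}
\label{sec:cone}

In this section we prove Theorem~\ref{t:3}. The main point is to find cone points on any maximally totally real submanifold of the boundary. The argument is of the kind used for local versions of Bochner's tube theorem and the edge-of-the-wedge theorem, and relies on Bishop's discs (cf.\ \cite{tum}).

Let $D\subset\C^n$ be a definable pseudoconvex open set whose boundary contains a nonempty open subset $\omega$ of $\R^n$. Let $x_0\in\omega$, and let $g$ be a wing in $D$ at $x_0$. Denote by $A(g)$ the set of $v\in\C^n$ such that
\begin{equation}\label{e:Ag}
x+ig(x,t)+sv'\in D
\end{equation}
whenever $(x,t,s,v')\in\R^n\times\R_{>0}\times\R_{>0}\times\C^n$ is close enough to $(x_0,0,0,v)$. Define $\Gamma(x_0)$ in the same way with $0$ in place of $g$.

Both sets are open and invariant under multiplication by positive numbers. They are also invariant under adding a real vector $b$, since $g(x+sb,t)-g(x,t)=O(st)$. Finally $A(g)\subset\Gamma(x_0)$: replace $v'$ by $v'-ig(x,t)/s$ in \eqref{e:Ag}, with $t$ much smaller than $s$.

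\begin{lemma}
\label{l:wing}
The set $A(g)$ is a connected component of $\Gamma(x_0)$.
\end{lemma}

\begin{proof}
Assume $x_0=0$. For an $\R^n$-valued function $y$ of class $C^{1,1/2}$ on the unit circle, let $Sy$ be the holomorphic map of the unit disc with $\im Sy=y$ on the circle and $\re Sy(1)=0$. Fix an arc about $1$; the functions $\tau,\beta,\chi,\chi_1$ below are smooth on the circle and vanish on this arc. Given a scalar function $\tau\ge0$ and an $\R^n$-valued function $\beta$, consider Bishop's equation
\[
y=g(x+\re Sy,\ t+\tau)+\beta .
\]
The operator $S$ is bounded on $C^{1,1/2}$, and $g(\cdot,0)=0$. By the implicit function theorem, for small data $(x,t,\tau,\beta)$ there is a unique small solution, which depends analytically on the data. It gives an analytic disc $f=x+Sy$ with $f(1)=x+ig(x,t)$. The boundary values of $f$ have the form
\begin{equation}\label{e:bv}
x'+ig(x',t+\tau)+i\beta,\qquad x'\in\R^n\text{ small}.
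\end{equation}
If $\tau=0$ and $\beta=0$, then $f$ is constant. Write $f(1-s)=f(1)+sE(s,x,t,\tau,\beta)$, where $E$ is continuous up to $s=0$. By Poisson's formula,
\begin{equation}\label{e:E}
E(0,0,0,0,\beta)=i\,m(\beta),\qquad m(\beta)=\frac1\pi\int_0^{2\pi}\frac{\beta(e^{i\theta})}{|1-e^{i\theta}|^2}\,d\theta .
\end{equation}

We shall use the following criterion. Fix small $\tau$ and $\beta$, and a nonzero scalar function $\chi\ge0$. Suppose that
\begin{itemize}
\item[(a)] the map $a\mapsto\im E(0,0,0,\tau,\beta+a\chi)$, $a\in\R^n$, has invertible derivative at $0$;
\item[(b)] for all small $x$, $a$ and $t>0$, the disc with data $(x,t,\tau,\beta+a\chi)$ can be deformed to a constant through analytic discs with boundaries in $D$.
\end{itemize}
Then $v=E(0,0,0,\tau,\beta)$ belongs to $A(g)$. Indeed, the discs in (b) lie in $D$, by the continuity principle. The one with $x+sb$ in place of $x$ takes the value $x+ig(x,t)+sv'$ at $1-s$ precisely when
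\[
b+i\,\frac{g(x+sb,t)-g(x,t)}{s}+E(s,x+sb,t,\tau,\beta+a\chi)=v'.
\]
As $(x,t,s)\to0$, the left side tends to $b+E(0,0,0,\tau,\beta+a\chi)$, uniformly for $(a,b)$ near $0$ in $\R^{2n}$. By (a), this limit is a diffeomorphism onto a neighbourhood of $v$. By degree theory, the equation is solvable for all $(x,t,s,v')$ near $(0,0,0,v)$, which proves the criterion. By \eqref{e:E}, condition (a) holds when $\tau=0$. By continuity, it also holds when $\beta=0$ and $\tau$ is small enough.

We apply the criterion three times. In each case we first choose the cutoff functions, then a small $\kappa>0$, and then take $x,a,t$ small in terms of $\kappa$.

\smallskip
\emph{$A(g)$ is nonempty.} Take $\beta=0$ and $\tau=\kappa\chi_1$, where $\chi_1\ge0$ equals $1$ on the support of $\chi$. Off this support, the boundary values \eqref{e:bv} lie on the wing. On it, they are within $C|a|$ of a compact part of the wing on which the parameter is at least $\kappa$. So they lie in $D$. Letting first $a$ and then $\kappa$ go to $0$ verifies (b).

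\smallskip
\emph{$A(g)$ is convex.} Let $iv_1,iv_2\in A(g)$, with $v_1,v_2$ real. Take $\tau=0$ and $\beta=\kappa(\chi v_1+\chi_1v_2)$, where $\chi,\chi_1\ge0$ have disjoint supports and $m(\chi)=m(\chi_1)=1$. The boundary values lie on the wing, or lie in $D$ by \eqref{e:Ag}, and (b) follows as before. Hence $i\kappa(v_1+v_2)\in A(g)$. In view of the invariance properties of $A(g)$, this proves convexity.

\smallskip
\emph{$A(g)$ is closed in $\Gamma(0)$.} Let $iv\in\Gamma(0)\cap\overline{A(g)}$, with $v$ real. We can write $iv$ as the midpoint of a segment $[iv_1,iv_2]\subset\Gamma(0)$ with $v_1,v_2$ real and $iv_1\in A(g)$. Choose $0\le\chi\le\chi_1$ such that $\chi_1>0$ on the support of $\chi$, $m(\chi_1)=1$ and $m(\chi)=1/2$. Take $\tau=0$ and
\[
\beta=\kappa\bigl(\chi_1v_1+\chi\,(v_2-v_1)\bigr).
\]
Off the support of $\chi$, the boundary values lie in $D$ because $iv_1\in A(g)$. On it, the points $x'+i\beta$ lie in a compact subset of $D$, because the segment lies in $\Gamma(0)$, and the remaining terms $ig(x',t)+ia\chi$ are small. The same is true if $\chi$ is multiplied by a number in $[0,1]$. Letting this number and then $\kappa$ go to $0$ verifies (b). Hence $i\,m(\beta)=i\kappa v\in A(g)$.

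\smallskip
Thus $A(g)$ is nonempty, connected, and both open and closed in $\Gamma(0)$.
\end{proof}

\begin{lemma}
\label{l:cone}
Some point of $\omega$ is a cone point of $D$.
\end{lemma}

\begin{proof}
We may assume that $\omega$ is a ball. The open sets $\Gamma(x)$, $x\in\omega$, form a definable family. For each $x$ we can choose one vector with rational real and imaginary parts in each component of $\Gamma(x)$. By Remark~\ref{rem:sub}\,(1) and Baire's theorem, after shrinking $\omega$ the same vectors $v_1,\dots,v_m$ serve for all $x\in\omega$. Shrinking $\omega$ again, we find $\ve>0$ such that
\begin{equation}\label{e:wedge}
x+sv\in D\qquad\text{for } x\in\omega,\ 0<s\le\ve,\ |v-v_j|\le2\ve,\ 1\le j\le m .
\end{equation}
Consider the definable open subsets of $D$
\[
U_j=\{z:\ z+sv\in D\ \text{ whenever } 0\le s\le\ve \text{ and } |v-v_j|\le\ve\}.
\]
Let $g$ be a wing in $D$ at a point $x_0\in\omega$. By Lemma~\ref{l:wing}, $A(g)$ contains exactly one $v_j$, and with it the closed ball of radius $\ve$ about $v_j$. Then $x_0+ig(x_0,t)\in U_j$ for small $t>0$. To see this, use \eqref{e:Ag} and the compactness of the ball for small $s$, and \eqref{e:wedge} for the remaining $s$. On the other hand, if the wing lies in $U_l$, then $v_l\in A(g)$, and so $l=j$.

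Consequently none of the sets $D\setminus\bigcup U_j$ and $U_j\cap U_l$, $j\ne l$, contains a wing at a point of $\omega$. By Remark~\ref{rem:sub}\,(4), their closures meet $\omega$ in nowhere dense sets. So there is $x\in\omega$ near which $D$ is the disjoint union of the open sets $U_j$. For small $r$, each component of $D\cap\B(x,r)$ lies in a single $U_j$. Hence $x$ is a cone point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3}]
Let $R(p)$ be the supremum of the numbers admissible at $p\in\partial\Omega$, or $0$ if there are none. This function is definable, by Remark~\ref{rem:sub}\,(1). If $r$ is admissible at $p$, then every positive number up to $r-|p-p'|$ is admissible at $p'$. So $R$ is continuous, and $Z=\{R=0\}$ is compact and subanalytic.

Let $\pi:\mathcal M\to Z$ be a uniformization. We claim that $\pi^*(dz_1\wedge\dots\wedge dz_n)=0$. Otherwise this form is nonzero on some $n$-dimensional analytic submanifold of $\mathcal M$. Complexifying the restriction of $\pi$ to it, we get a biholomorphism $\Psi$, defined near a closed ball $\overline B$ centred at $0\in\C^n$, with $\Psi(B\cap\R^n)\subset Z$. By Lemma~\ref{l:cone}, the set $D=B\cap\Psi^{-1}(\Omega)$ has a cone point in $B\cap\R^n$. Being a cone point is a local property, invariant under diffeomorphisms. So $Z$ contains a cone point of $\Omega$, a contradiction.

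It follows that the local complexifications of $\pi$ have rank less than $n$ everywhere. By compactness of $\mathcal M$, there are finitely many holomorphic maps $\pi_i:\{y\in\C^{m_i}:|y|<2\}\to\B(0,1)$, of rank less than $n$, such that
\begin{equation}\label{e:cover}
Z\subset\bigcup_i\pi_i(\{|y|\le1\}).
\end{equation}
The image of each $\pi_i$ is contained in a countable union of complex submanifolds of positive codimension, and so is pluripolar.
\end{proof}

The image of a holomorphic map of rank less than $n$ need not lie in a complex hypersurface, even locally. The next lemma provides a substitute for such a hypersurface, by the usual construction of an auxiliary polynomial.

\begin{lemma}
\label{l:polar}
For every large $M$ there are a polynomial $P$ and an integer $N$ such that $\Theta=N^{-1}\log|P|$ has the following properties:
\begin{enumerate}
\item $\Theta\le0$ on $\B(0,1)$;
\item $\Theta\le-M$ within distance $\exp(-CM^n)$ of $Z$;
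\item the set $\{z\in\B(0,1):\Theta(z)\le-M/2\}$ has volume at most $Ce^{-M/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the linear map which sends a polynomial $P$ of degree at most $N$ to the $k$-jet of $P\circ\pi_i$ at a point $y$. If the rank of $\pi_i$ is constant near $y$, then $P\circ\pi_i$ depends on at most $n-1$ local coordinates, so this linear map has rank at most $(k+1)^{n-1}$. Such points $y$ are dense. By semicontinuity, the same bound holds at $y=0$.

Take $N=\lceil C_1M^{n-1}\rceil$ and $k=\lceil2MN\rceil$. Vanishing of the $k$-jets of all the $P\circ\pi_i$ at $0$ imposes at most $C(MN)^{n-1}$ independent linear conditions. If $C_1$ is large, this is less than $N^n/n!$. So there is a nonzero solution $P$, which we normalize by $\sup_{\B(0,1)}|P|=1$. By the Schwarz lemma and \eqref{e:cover}, $|P|\le2^{-k}$ on $Z$. By Cauchy's estimates, $|P|\le C2^{-k}\le e^{-MN}$ within distance $2^{-k}$ of $Z$. This proves (1) and (2).

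The Remez inequality of Brudnyi and Ganzburg \cite{bg} states that a real polynomial $p$ of degree at most $l$ satisfies $\sup_{\B(0,1)}|p|\le(C/\operatorname{vol}E)^l\sup_E|p|$ for every set $E\subset\B(0,1)$ of positive volume, where $C$ depends only on $n$. With $p=|P|^2$ and $l=2N$ it gives (3).
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

\subsection{Proof of Theorem~\ref{t:1}}

Assume first that $\Aq(\partial\Omega)=\varnothing$. Propositions~\ref{p:loj} and~\ref{p:psi} provide $\psi$, $C_0$ and $\eta$. We shall prove that
\begin{equation}\label{e:shell}
\int_{\{\delta/2<d<2\delta\}}|u|^2\le C\delta^{\eta/2}\,Q(u)
\end{equation}
for all $u\in\Dq$ and all small $\delta$.

Apply Lemma~\ref{l:polar} with $M=8(n+1)\log\frac1\delta$, and put $\Omega'=\{z\in\Omega:\Theta(z)>-M\}$. The points of $\Omega'$ are at distance more than $\rho=\exp(-CM^n)$ from $Z$. Let
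\[
\Sigma=\{p\in\partial\Omega:\dist(p,Z)\ge\rho/2\}.
\]
(If $Z$ is empty, take $\Theta=0$ and $\Sigma=\partial\Omega$.) By Remark~\ref{rem:sub}\,(2), the minimum of $R$ on $\Sigma$ is at least a fixed power of $\rho$. Hence, for a large constant $C'$, the number $r=\exp(-C'M^n)$ is admissible at every point of $\Sigma$ and is smaller than $\delta$ and $\rho$. Put
\[
s=r^{9C_0/\eta},\qquad\ell=\log\frac1s,\qquad\text{so that}\qquad\ell\le C\Bigl(\log\frac1\delta\Bigr)^n .
\]

\smallskip
\emph{Step 1. A barrier.} Let $p\in\Sigma$. On each component $U$ of $\Omega\cap\B(p,r)$, with $\nu$ the vector from Definition~\ref{d:cone}, define
\[
b_p(z)=\max\Bigl\{0,\ \frac{\psi(z+s\nu)}{\ell}-\frac12-8C_0\,\frac{|z-p|^2}{r^2}\Bigr\}.
\]
Since $d(z+s\nu)\ge rs\ge s^2$, we have $\psi(z+s\nu)\le2C_0\ell$. So $b_p\le2C_0$, and $b_p=0$ where $|z-p|\ge r/2$. Extend $b_p$ by zero to $\Omega$.

We claim that $H_qb_p\ge0$. Near a point where $\psi(z+s\nu)\le\ell/3$, the function $b_p$ vanishes. On the open set where $\psi(z+s\nu)>\ell/3$ we have $d(z+s\nu)^{-\eta}\ge s^{-\eta/(3C_0)}=r^{-3}$. There the second entry of the maximum satisfies
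\[
H_q\ge c\,r^{-3}/\ell-8qC_0r^{-2}\ge0
\]
for small $\delta$, which proves the claim. Moreover, if $|z-p|\le s$, then $d(z+s\nu)\le2s$, and so $b_p(z)\ge1/4$.

Let $b$ be the maximum of the $b_p$ over a finite $s/2$-dense subset of $\Sigma$. Then $b$ is continuous, $0\le b\le2C_0$, and $H_qb\ge0$. If $z\in\Omega'$ and $d(z)\le s/2$, then any boundary point nearest to $z$ lies in $\Sigma$. Therefore
\[
b\ge\tfrac14\ \text{ on }\Omega'\cap\{d\le s/2\},\qquad b=0\ \text{ on }\{d\ge\delta/2\}.
\]

\smallskip
\emph{Step 2. A bounded weight.} Define on $\Omega'$
\[
\lambda_1=\begin{cases}\max\{\psi,\ 8C_0\ell\,b\}&\text{where }d>s/4,\\ 8C_0\ell\,b&\text{where }d<s/2.\end{cases}
\]
On the overlap $\psi\le2C_0\ell\le8C_0\ell\,b$, so the formulas agree. We have $H_q\lambda_1\ge0$ and $0\le\lambda_1\le K:=16C_0^2\ell$. Also $\lambda_1=\psi$ where $d>\delta/2$. Next put
\[
\lambda_2=\max\bigl\{0,\ \lambda_1+K(6+8\Theta/M)\bigr\}\qquad\text{on }\Omega'.
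\]
This function vanishes where $\Theta\le-7M/8$. It therefore extends by zero to a continuous function on $\Omega$ with $H_q\lambda_2\ge0$ and $0\le\lambda_2\le7K$. On the open set
\[
O=\{\delta/2<d<2\delta\}\cap\{\Theta>-M/2\}
\]
the difference $\lambda_2-\psi$ is plurisubharmonic, so $H_q\lambda_2\ge c\,\delta^{-\eta}$ there. The weighted estimate of Lemma~\ref{l:L2} gives
\[
\int_O|u|^2\le C\Bigl(\log\frac1\delta\Bigr)^n\delta^\eta\,Q(u)\le C\delta^{\eta/2}Q(u).
\]

\smallskip
\emph{Step 3. The rest of the shell.} Let $\chi_t$ be a smooth cutoff function, equal to $1$ on $\{d\ge t\}$ and to $0$ on $\{d\le t/2\}$, with gradient $O(1/t)$. On compactly supported forms, $Q$ is a constant multiple of the Dirichlet integral. Since also $\|u\|^2\le CQ(u)$, we have
\begin{equation}\label{e:int}
\|\chi_tu\|_1^2\le Ct^{-2}Q(u).
\end{equation}
The set $E=\{\delta/2<d<2\delta\}\setminus O$ has volume at most $Ce^{-M/2}=C\delta^{4(n+1)}$. By H\"older's inequality and the Sobolev embedding of $W^1(\C^n)$ in $L^{2+2/n}$,
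\[
\int_E|u|^2\le C(\operatorname{vol}E)^{1/(n+1)}\,\|\chi_{\delta/2}u\|_1^2\le C\delta^2Q(u).
\]
This proves \eqref{e:shell}.

\smallskip
\emph{Step 4. The Sobolev norm.} Summing \eqref{e:shell} over dyadic $\delta$ gives $\|(1-\chi_t)u\|^2\le Ct^{\eta/2}Q(u)$. Extend $u$ by zero, let $h\in\C^n$ be small, and take $t=|h|^{1/2}$. Using \eqref{e:int}, we obtain
\[
\|u(\cdot+h)-u\|^2_{L^2(\C^n)}\le C\bigl(t^{\eta/2}+|h|^2t^{-2}\bigr)Q(u)\le C|h|^{\eta/4}Q(u).
\]
Hence \eqref{e:sub} holds for every $\ve<\eta/8$.

\smallskip
Finally, drop the assumption $\Aq(\partial\Omega)=\varnothing$, and let $p\in\partial\Omega\setminus\overline{\Aq(\partial\Omega)}$. Choose an open ball $B$ about $p$ that misses $\Aq(\partial\Omega)$. The boundary of $\Omega\cap B$ lies in $(B\cap\partial\Omega)\cup\partial B$. A sphere contains no complex germ of positive dimension, so this boundary contains no germ of dimension $q$. A form in $\Dq$ that vanishes outside a compact subset of $B$ belongs to the corresponding space on $\Omega\cap B$, with the same value of $Q$. The estimate at $p$ thus follows from the first part applied to $\Omega\cap B$.
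\qed

\subsection{Proof of Theorem~\ref{t:2}}

By Theorem~\ref{t:1} and Corollary~\ref{c:tame}, we only have to show that no subelliptic estimate holds at a point of $\overline{\Aq(\partial\Omega)}$. As in the smooth case \cite{cat1,dp}, we test the estimate on a holomorphic function with a singularity on the germ. Estimates of higher order are not available on $\Omega$, and we replace them by iterated differences.

The points at which a subelliptic estimate holds form an open set. Suppose that it meets $\overline{\Aq(\partial\Omega)}$. Then it contains a $q$-dimensional complex manifold $V\subset\partial\Omega$, near which $\Omega$ lies above a graph in the direction of a unit vector $\nu$. Since $V$ contains no segment parallel to $\nu$, there is a point of $V$ at which $\nu$ is not tangent to $V$. Take it as the origin. Choose complex linear coordinates $(z',z'')\in\C^q\times\C^{n-q}$, not necessarily orthonormal, with $T_0V=\{z''=0\}$ and $\nu\in\{z'=0\}$.

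Write $B_t=\B(0,t)$. Choose $\rho>0$ so that \eqref{e:sub} holds, with some $\ve\le1$, for forms supported in $B_{4\rho}$, and so that $z+s\nu\in\Omega$ for $z\in\overline\Omega\cap\overline{B_{4\rho}}$ and all small $s>0$. By Remark~\ref{rem:sub}\,(2), these points satisfy $d(z+s\nu)\ge s^N$ for some $N$. Replace $V$ by a small piece of it which is a graph over $\{|z'|<a\}$ and lies in $B_{\rho/2}$.

There is $s_0>0$ such that $-s\nu\notin\Omega$ for $0\le s\le s_0$. By the Ohsawa--Takegoshi theorem \cite{ot}, a square integrable holomorphic function on a complex linear section of $\Omega$ extends to a square integrable holomorphic function on $\Omega$. So there is such a function $f$ with
\[
f(\zeta\nu)=\sqrt{\zeta/(\zeta+s_0)}\qquad\text{whenever }\zeta\in\C,\ \zeta\nu\in\Omega .
\]
Let $dz'=dz'_1\wedge\dots\wedge dz'_q$. Let $\chi(z')\ge0$ be a nonzero smooth radial function supported in $\{|z'|\le a/2\}$. Then $\alpha=f\chi\,d\bar z'$ is a $\db$-closed $(0,q)$-form.

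For small $\delta>0$, put $H\beta=\beta(\cdot+\delta\nu)-\beta$. For a $(0,q)$-form $\beta$, let $\Lambda(\beta)$ be the mean of the integrals $\int_{V+\delta\nu+y}\beta\wedge dz'$ over the ball $|y|<\delta^N/2$ in $\{z'=0\}$. Then
\begin{equation}\label{e:Lam}
|\Lambda(\beta)|\le C\delta^{-nN}\|\beta\|_{L^2(\Omega\cap B_\rho)}.
\end{equation}
By Stokes' theorem, $\Lambda(\db v)=0$ if $v\in\Dom\db$ vanishes for $|z'|\ge3a/4$. Fix an integer $k$ with $k\ve>nN+1$. The $k$-th differences of the square root do not vanish, so the mean value property gives
\begin{equation}\label{e:low}
|\Lambda(H^k\alpha)|=c\,|(H^kf)(\delta\nu)|\ge c'\delta^{1/2}.
\end{equation}
We shall contradict this by showing that $H^k\alpha$ is cohomologous to a very small form.

The operator $D=\db+\db^*$, acting on forms of all degrees $(0,j)$, is self-adjoint. Multiplication by a function $h\in C^\infty(\C^n)$ preserves its domain, and $\|[D,h]\|\le C\sup|\nabla h|$. By the usual energy estimate, $e^{itD}$ has finite propagation speed. Let $\Phi$ be an even Schwartz function with $\Phi(0)=1$ whose Fourier transform is supported near $0$. Put $\mathcal R=\Phi(D)$, and let $\mathcal S$ be the degree-lowering part of $\Phi_1(D)$, where $\Phi_1(x)=(1-\Phi(x))/x$. These operators are bounded on $L^2$ and take values in $\Dom D$. The operator $\mathcal R$ preserves degrees, and
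\begin{equation}\label{e:hom}
1-\mathcal R=\db\mathcal S+\mathcal S\db\quad\text{on }\Dom\db,\qquad Q(\mathcal R\beta)\le C\|\beta\|^2 .
\end{equation}
The Fourier transform of $\Phi_1$ is also supported near $0$. So, given $\tau>0$, we can choose $\Phi$ such that $\mathcal R$ and $\mathcal S$ enlarge supports by at most $\tau$. We fix $\tau$ with $k\tau$ much smaller than $a$ and $\rho$, and let $\delta<\tau$.

Let $\xi\in C_0^\infty(B_{3\rho})$ be equal to $1$ on $B_{2\rho}$. Define forms in $\Dom\db$ by $\alpha_0=\alpha$, $v_0=0$, and
\[
\alpha_{j+1}=\xi\,H\mathcal R\alpha_j,\qquad v_{j+1}=\xi\,H(v_j+\mathcal S\alpha_j).
\]
The subelliptic estimate, applied to a cutoff of $\mathcal R\alpha_j$, gives $\|\alpha_{j+1}\|\le C\delta^\ve\|\alpha_j\|$. We claim that
\[
H^j\alpha=\alpha_j+\db v_j\qquad\text{on }\Omega\cap B_{2\rho-2j\tau},\quad0\le j\le k.
\]
Indeed, if this holds for $j$, then $\db\alpha_j=0$ on that set. So $\mathcal S\db\alpha_j$ vanishes on a ball whose radius is smaller by $\tau$, and there $H^j\alpha=\mathcal R\alpha_j+\db(v_j+\mathcal S\alpha_j)$ by \eqref{e:hom}. Applying $H$ gives the claim for $j+1$.

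Translation by $\delta\nu$ does not change $z'$, so $v_k$ vanishes for $|z'|\ge3a/4$. Hence, by \eqref{e:Lam},
\[
|\Lambda(H^k\alpha)|=|\Lambda(\alpha_k)|\le C\delta^{k\ve-nN}\le C\delta .
\]
For small $\delta$ this contradicts \eqref{e:low}.
\qed

\section{Appendix: The weighted estimate}
\label{sec:app}

The following estimate is well known (cf.\ \cite{str1,str2}). We include the approximation argument, since we use it with no assumption on the boundary.

\begin{lemma}
\label{l:L2}
Let $\Omega$ be a bounded pseudoconvex open set. Let $\lambda$ be continuous on $\Omega$, with $0\le\lambda\le K$ and $H_q\lambda\ge0$. If $H_q\lambda\ge m$ on an open set $O\subset\Omega$, where $m>0$ is a constant, then
\[
m\int_O|u|^2\le CK\,Q(u)\qquad\text{for all }u\in\Dq,
\]
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
On a smoothly bounded pseudoconvex set, and for $b\le0$ of class $C^2$ up to the boundary, the twisted Morrey--Kohn--H\"ormander formula gives $\int e^b\mu\,|u|^2\le CQ(u)$, where $\mu$ is the sum of the $q$ smallest eigenvalues of $\LL b$ (see \cite[Ch.\,2 and 4]{str2}). With $b=\lambda/K-1$, this proves the lemma for smooth data.

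Exhaust $\Omega$ by smoothly bounded pseudoconvex sets $\Omega_j\Subset\Omega$. Let $P_j$ be the orthogonal projection onto the $\db$-closed $(0,q-1)$-forms on $\Omega_j$. By H\"ormander's theorem, there is a form $u_j$ in the space $\Dq$ of $\Omega_j$ with
\[
\db u_j=\db u,\qquad\db^*u_j=(1-P_j)(\db^*u)\qquad\text{on }\Omega_j .
\]
It satisfies $Q(u_j)\le Q(u)$ and $\|u_j\|^2\le CQ(u)$. Extend the $u_j$ by zero, and let $u_\infty$ be a weak limit point. Then $\db u_\infty=\db u$. If $v\in\Dom\db$ is a $(0,q-1)$-form on $\Omega$, then every weak limit point of $P_jv$ is $\db$-closed, hence orthogonal to $\db^*u$. Therefore
\[
(u_j,\db v)_{\Omega_j}=(\db^*u,\,v-P_jv)_{\Omega_j}\longrightarrow(\db^*u,v)=(u,\db v).
\]
So $u-u_\infty$ is $\db$-closed and orthogonal to the range of $\db$, and thus $u_\infty=u$. Apply the smooth case to $u_j$ and to a mollification of $\lambda$. By weak lower semicontinuity of the norm, we get the estimate with $O$ replaced by any of its compact subsets, and hence on $O$.
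\end{proof}

\end{document}
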